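# Thresholds for all factors in random and randomly perturbed graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the threshold for an $H$-factor in the binomial random graph for every graph $H$, and likewise for every uniform hypergraph. This proves the 2008 conjecture of Johansson, Kahn and Vu. We then determine, for every graph $H$ and all but finitely many $\alpha$, how many random edges must be added to a graph of minimum degree $\alpha n$ to create an $H$-factor. Apart from those finitely many values, this solves the general tiling problem posed by Han, Morris and Treglown. Both results follow from one transference theorem.

## 1. Introduction

An *$H$-factor* is a collection of vertex-disjoint copies of $H$ covering all vertices of the host graph. Throughout, $H$ is fixed and has $h\ge2$ vertices, and $n\to\infty$ through multiples of $h$. "Whp" means with probability tending to 1. We write $G^k(n,p)$ for the binomial random $k$-uniform hypergraph ($k$-graph), and $G(n,p)=G^2(n,p)$.

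For a $k$-graph $F$ and $S\subseteq V(F)$, let $e(S)$ be the number of edges inside $S$, and put
$$m_0(F)=\max_{|S|\ge1}\frac{e(S)}{|S|},\qquad m_1(F)=\max_{|S|\ge2}\frac{e(S)}{|S|-1}.$$
Suppose $d>0$ and $m_1(F)\le d$. A nonempty set $S$ is *tight* if $e(S)=d(|S|-1)$. Define
$$s_d(F,u)=\min\{e(S): S\text{ tight},\ u\in S,\ |S|\ge2\},\qquad s_d(F)=\max_{u\in V(F)}s_d(F,u).$$
We use the conventions $\min\emptyset=\infty$ and $(\log n)^{1/\infty}=1$.

### 1.1 Random graphs

**Theorem 1.** *Let $k\ge2$ and let $H$ be a $k$-graph with at least one edge. Put $d=m_1(H)$, $s=s_d(H)$ and $p^*=n^{-1/d}(\log n)^{1/s}$. There are $c,C>0$ such that $G^k(n,p)$ whp has an $H$-factor if $p\ge Cp^*$, and whp has none if $p\le cp^*$.*

This threshold was conjectured by Johansson, Kahn and Vu [15]. After earlier work of Ruciński [24] and Alon and Yuster [1], they proved it for strictly 1-balanced $H$, that is, when $V(H)$ is the only tight set with more than one vertex. For general $H$ they determined the threshold up to a factor $n^{o(1)}$. Gerke and McDowell [10] settled the graphs with $s=\infty$. For strictly 1-balanced $H$ the leading constant is also known, by work of Kahn [16], Riordan [23], Heckel [13], and Burghart, Heckel, Kaufmann, Müller and Pasch [7]. To our knowledge the general conjecture has remained open.

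### 1.2 Randomly perturbed graphs

Let $p(H,\alpha)$ be the threshold for $G\cup G(n,p)$ to contain an $H$-factor, where $G$ is a worst-case $n$-vertex graph with $\delta(G)\ge\alpha n$. It is defined to be 0 if no random edges are needed. The main known results are as follows.

- The Hajnal–Szemerédi theorem [11] gives $p(H,\alpha)=0$ for $\alpha\ge1-1/h$. Kühn and Osthus [20] determined the minimum degree above which no random edges are needed.
- Balogh, Treglown and Wagner [4] proved that $p(H,\alpha)=n^{-1/m_1(H)}$ for $0<\alpha<1/h$.
- Han, Morris and Treglown [12] proved that $p(K_h,\alpha)=n^{-2/j}$ for $1-j/h<\alpha<1-(j-1)/h$ and $2\le j\le h$. The endpoints were settled in [5, 2, 3], and cycles were treated in [6].

Han, Morris and Treglown posed the problem for arbitrary $H$, describing it as wide open for larger $\alpha$. Our answer has three parameters, one for each type of obstruction.

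Fix $0<\alpha<1-1/h$ and put
$$r=\lceil 1/(1-\alpha)\rceil,\qquad \tau=1-(r-1)(1-\alpha).$$
A *pattern* is a graph $Q$ in which loops are allowed. For any map $f:V(H)\to V(Q)$, let $H_f$ be the spanning subgraph of $H$ formed by the edges $xy$ with $f(x)f(y)\notin E(Q)$. These are the edges that the random graph must provide. The *size vector* of $f$ is $(|f^{-1}(v)|)_{v\in V(Q)}$. An *$r$-colouring* is any map into the pattern $K_r$ with vertex set $[r]$. For an $r$-colouring, $H_f$ consists of the monochromatic edges.

**Space.** Let $d$ be the minimum of $m_1(H_f)$ over $r$-colourings with $|f^{-1}(1)|\le\tau h$.

**Covering.** If $d>0$, let $s$ be the maximum of $s_d(H_f)$ over all $r$-colourings with $m_1(H_f)\le d$. There is no restriction on class sizes here.

**Divisibility.** Let $\mu(Q)$ be the least $t\ge0$ such that the size vectors of the maps with $m_0(H_f)\le t$ generate the group
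$$\Big\{z\in\mathbb Z^{V(Q)}: h\text{ divides }\sum_v z_v\Big\}.$$
Let $K_\infty$ be a single vertex with a loop. Put $\kappa(a)=a/(a-1)$ and $\kappa(\infty)=1$. Let $\mathcal D$ consist of $K_r$ and all disjoint unions $K_a\sqcup K_b$ with
$$a,b\in\{2,\dots,h-1\}\cup\{\infty\},\qquad \kappa(a)+\kappa(b)<1/\alpha.$$
Such unions occur only for $\alpha<1/2$. Put $\mu=\max_{Q\in\mathcal D}\mu(Q)$.

Finally, let $E_h$ consist of the numbers $1-j/(h\ell)$ with $j,\ell\in[h]$, together with the numbers $1/(\kappa(a)+\kappa(b))$ with $a,b\in\{2,\dots,h-1\}\cup\{\infty\}$. Then $|E_h|\le2h^2$, and $d,s,\mu$ are constant between consecutive points of $E_h$.

**Theorem 2.** *Let $H$ be any graph and let $\alpha\in(0,1-1/h)\setminus E_h$. Put $p_1=n^{-1/d}(\log n)^{1/s}$ and $p_2=n^{-1/\mu}$, where $p_1=0$ if $d=0$ and $p_2=0$ if $\mu=0$. Then*
$$p(H,\alpha)=\max\{p_1,p_2\}.$$
*More precisely, there are $c,C>0$ such that the following hold.*

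*(a) Suppose $p\ge Cp_1$, and either $\mu=0$ or $p/p_2\to\infty$. For any sequence of $n$-vertex graphs $G$ with $\delta(G)\ge\alpha n$, whp $G\cup G(n,p)$ has an $H$-factor.*

*(b) Suppose $d>0$ and $p\le cp_1$, or $\mu>0$ and $p=o(p_2)$. Then there are $n$-vertex graphs $G$ with $\delta(G)\ge\alpha n$ such that whp $G\cup G(n,p)$ has no $H$-factor.*

By monotonicity in $\alpha$, this also gives the threshold at each point of $E_h$ where the answers on the two sides agree. We do not determine it at the jumps themselves. Section 7 gives examples. One of them shows that, unlike for cliques, a logarithmic factor can persist on a whole interval of $\alpha$.

### 1.3 Method

Riordan [23] showed that, for strictly 1-balanced $H$, the random graph contains a binomial random family of copies of $H$ that is large enough to contain a factor. For general $H$ this fails, because copies of $H$ cluster on tight subgraphs, of which there may be far fewer than $n\log n$.

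We choose a root $u$ and first expose the maximal tight subgraphs of $H-u$, which we call pieces. The pieces need not cover all vertices, so they can be packed greedily, and subsampling makes the packing optimally spread. Once the pieces are contracted, every nontrivial tight set contains the root. This allows Riordan's coupling to be applied to the remaining edges at exactly the conjectured density. The fractional expectation threshold theorem [9] then gives the factor.

For Theorem 2 we combine this with the division into deterministic and random edges used in [12], the regularity scheme of [20], and lattices of size vectors as in [17].

## 2. Tools

The notation $\tilde O$ hides factors $(\log n)^{O(1)}$. For a finite set $X$, the random subset $X_q$ contains each element independently with probability $q$. We use the inequalities of Chernoff, Azuma, Harris and Janson; see [14].

A random subset $M$ of $X$ is *$q$-spread* if $\mathbb P(S\subseteq M)\le q^{|S|}$ for all $S\subseteq X$.

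**Theorem 3** (Frankston, Kahn, Narayanan and Park [9]; see also [22]). *There is an absolute constant $C_0$ such that the following holds. If a family of subsets of $X$ has a $q$-spread random member, and $C_0q\log|X|\le\pi\le1$, then $X_\pi$ contains a member of the family with probability $1-o(1)$ as $|X|\to\infty$.*

### The labelled model

Fix a $k$-graph $F$. An *element* is a map $e\to[n]$ whose domain is an edge $e$ of $F$. It need not be injective. In the *labelled model of density $q$*, each element is present independently with probability $q$. A map $\phi:S\to[n]$, with $S\subseteq V(F)$, is *present* if $\phi|_e$ is present for every edge $e\subseteq S$.

The images of the present injective elements form a binomial random $k$-graph of density at most $k!\,e(F)q$. So if $p\ge k!\,e(F)q$, we may assume that every present injection $V(F)\to[n]$ embeds $F$ in $G^k(n,p)$.

**Lemma 4.** *Suppose $F$ has an edge, and let $\mathcal K$ be a set of at least $\xi n^{v(F)}$ injections $V(F)\to[n]$. Put $\Phi=\min\{n^{|S|}q^{e(S)}:e(S)>0\}$. The probability that no member of $\mathcal K$ is present is at most $e^{-c\Phi}$, where $c=c(F,\xi)>0$. The same holds for the probability that no member embeds $F$ in $G^k(n,q)$.*

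*Proof.* The expected number of present members is at least $\xi n^{v(F)}q^{e(F)}$. Classify ordered pairs of members that share an element by the set $S$ on which they agree. The sum of their joint probabilities is at most
$$\sum_{S:\,e(S)>0}n^{2v(F)-|S|}q^{2e(F)-e(S)}\le 2^{v(F)}n^{2v(F)}q^{2e(F)}/\Phi.$$
Apply Janson's inequality. For the last assertion, use the labelled model of density $q/(k!\,e(F))$. ∎

### A coupling

The next lemma is an abstract form of Riordan's thinning argument [23].

**Lemma 5.** *Let $(A_\phi)_{\phi\in\mathcal C}$ be a finite indexed family of $\ell$-subsets of a finite set $Y$, and let $0<2\pi\le q^\ell$ with $0<q\le1$. For $\mathcal R\subseteq\mathcal C$ write $A(\mathcal R)=\bigcup_{\phi\in\mathcal R}A_\phi$. Call $\mathcal R$ **tame** if, for every $\phi\in\mathcal R$,*
$$\sum_{\phi'\in\mathcal C:\ A_{\phi'}\cap A_\phi\ne\emptyset}\pi\, q^{-|A_{\phi'}\cap A(\mathcal R)|}\le\frac14.\tag{1}$$
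*Then $\mathcal R=\mathcal C_\pi$ and $Y_q$ can be coupled so that $A(\mathcal R)\subseteq Y_q$ whenever $\mathcal R$ is tame.*

*Proof.* Give each $\phi$ an independent coin with success probability $2\pi q^{-\ell}$. Let $E_\phi$ be the event that this coin succeeds and $A_\phi\subseteq Y_q$.

Process the indices in order. Let $\pi_\phi$ be the conditional probability of $E_\phi$ given the history.

- If $\pi_\phi\ge\pi$, then with probability $\pi/\pi_\phi$ test whether $E_\phi$ holds, revealing nothing else. Put $\phi$ in $\mathcal R$ exactly when the test is made and is positive.
- If $\pi_\phi<\pi$, put $\phi$ in $\mathcal R$ with probability $\pi$, without a test.

Each index is accepted with conditional probability $\pi$, so $\mathcal R$ is distributed as $\mathcal C_\pi$. It suffices to show that if $\mathcal R$ is tame, then no index was accepted without a test.

Suppose $\phi$ is the first such index, and let $\mathcal R'$ be the set accepted before it. Conditioning only on the earlier positive tests gives a product measure $\mathbb P'$. Let $\mathcal N_1$ be the set of indices $\phi'$ that earlier tested negative and have $A_{\phi'}\cap A_\phi\neq\emptyset$. Let $\mathcal N_0$ be the set of other indices that earlier tested negative. Let $D_i$ be the event that no $E_{\phi'}$ with $\phi'\in\mathcal N_i$ holds.

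Under $\mathbb P'$, the event $D_0$ is independent of $E_\phi$. Both $D_0$ and $D_1$ are decreasing, and $\mathbb P'(\cdot\mid E_\phi)$ is a product measure. By Harris's inequality,
$$\pi_\phi=\mathbb P'(E_\phi\mid D_0\cap D_1)\ge\mathbb P'(E_\phi)\,\mathbb P'(D_1\mid E_\phi\cap D_0)\ge2\pi\,\mathbb P'(D_1\mid E_\phi).$$
Since $\mathcal R'\cup\{\phi\}\subseteq\mathcal R$, a union bound and (1) give
$$1-\mathbb P'(D_1\mid E_\phi)\le\sum_{\phi'\in\mathcal N_1}2\pi\, q^{-|A_{\phi'}\cap A(\mathcal R'\cup\{\phi\})|}\le\frac12.$$
Thus $\pi_\phi\ge\pi$, a contradiction. ∎

## 3. The transference theorem

Fix $d>0$, a $k$-graph $F$ on $h\ge2$ vertices with $m_1(F)\le d$, and a root $u\in V(F)$. In this section $s=s_d(F,u)$.

For nonempty $S\subseteq V(F)$ put
$$\operatorname{def}(S)=|S|-1-e(S)/d\ge0.$$
This function is submodular on intersecting pairs and vanishes exactly on tight sets. Hence the union and intersection of two intersecting tight sets are tight. Singletons are tight, and tight sets induce connected subgraphs.

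It follows that the maximal tight subsets $P_1,\dots,P_m$ of $V(F)\setminus\{u\}$ partition that set. These sets and $P_0=\{u\}$ are the *pieces*. For a nonempty subset $U$ of a piece, let $\overline U$ be the smallest tight set containing $U$. It lies in the same piece.

A *tiling* is a set of injections $V(F)\to[n]$ with disjoint images. It *lies in* a $k$-graph if each injection embeds $F$ in that $k$-graph.

Let $W_1,\dots,W_r\subseteq[n]$ be disjoint, and let $N$ be a positive integer with
$$(h-1)N+\eta n\le|W_j|\quad\text{for all }j.\tag{2}$$
A *supply* consists of a list of $N$ injections $P_i\to W_j$ for every $i\in[m]$ and $j\in[r]$, with all $rmN$ images disjoint. A tiling is *built from* a subfamily $\mathcal L'$ of a supply if $\phi|_{P_i}\in\mathcal L'$ for every member $\phi$ of the tiling and every $i\in[m]$.

Given a family $\mathcal U$ of tilings, call a supply *good* if, after any deletion of at most $\eta n$ of its members, there is a $Kn^{-m}$-spread random member of $\mathcal U$ built from what remains.

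**Theorem 6.** *For all $F,d,u,r$ as above and $K,\eta>0$ there is $C$ such that the following holds. Suppose $W_1,\dots,W_r,N,\mathcal U$ depend on $n$, condition (2) holds, and a uniformly random supply is whp good. If $p\ge Cn^{-1/d}(\log n)^{1/s}$, then whp some member of $\mathcal U$ lies in $G^k(n,p)$.*

To prove this, choose large constants $\lambda_0,K_1,C_1$, in this order, and set
$$\lambda=C_1(\log n)^{1/s},\qquad q=\lambda n^{-1/d},\qquad \Delta=K_1\log n.$$
It suffices to find a member of $\mathcal U$ all of whose maps are present in the labelled model of density $q$.

An edge of $F$ is *inner* if it lies within a piece. Otherwise it is a *link*. We use the same words for the corresponding elements. Let $e_0$ be the number of inner edges, and put
$$\pi=\Delta\, n^{-m}\lambda^{-e_0}.$$

### 3.1 Exposing the pieces

Expose the inner elements. Put $K_0=2$ if $s<\infty$, and $K_0=\log n$ if $s=\infty$. A present map $\psi:P\to[n]$ on a piece $P$ is *typical* if, for every nonempty $U\subseteq P$, at most $K_0\lambda^{e(P)-e(\overline U)}$ present maps $P\to[n]$ agree with $\psi$ on $U$. Maps on singleton pieces are always present and typical.

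**Lemma 7.** *Conditional on being present, any given $\psi:P\to[n]$ is whp typical.*

*Proof.* Fix $U$, condition on $\psi$ being present, and let $X$ count the present maps that agree with $\psi$ on $U$. For $U\subseteq S\subseteq P$, the maps agreeing with $\psi$ exactly on $S$ contribute $(1+o(1))a_S$ to $\mathbb EX$, where
$$a_S=n^{|P|-|S|}q^{e(P)-e(S)}=n^{-\operatorname{def}(S)}\lambda^{e(P)-e(S)}.$$
If $S\ne\overline U$, then either $S$ is not tight, or it is tight and has more edges than $\overline U$. In both cases $a_S=O(a_{\overline U}/\lambda)$. Hence $\mathbb EX=O(a_{\overline U})$, and Markov's inequality settles the case $s=\infty$.

If $s<\infty$, then $\lambda\to\infty$, so $\mathbb EX=(1+o(1))a_{\overline U}$. For a pair $\psi',\psi''$ counted by $X^2$, let $S$ be the set on which $\psi'=\psi$, and let
$$S'=\{x:\psi''(x)\in\{\psi(x),\psi'(x)\}\}.$$
Each edge not contained in $S'$ requires a new element for $\psi''$. Therefore
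$$\mathbb EX^2\le\sum_{S,S'\supseteq U}2^{|S'\setminus S|}a_Sa_{S'}=(1+o(1))a_{\overline U}^2.$$
Chebyshev's inequality gives $X\le2a_{\overline U}$ whp. ∎

A *candidate* is a map $V(F)\to[n]$, not necessarily injective, whose restriction to every piece is present and typical. Let $\mathcal C$ be the set of candidates. The following bounds hold for every outcome of the inner elements.

- **(C1)** At most $K_0\lambda^{e(P)-e(\overline U)}$ typical maps on a piece $P$ have prescribed values on a nonempty $U\subseteq P$. In particular, there are at most $K_0n\lambda^{e(P)}$ typical maps on $P$.
- **(C2)** The number of candidates with prescribed values on a set meeting $t$ pieces is $\tilde O(n^{m+1-t})$.

**Lemma 8.** *Whp the inner elements are such that there is a $2Kn^{-m}\lambda^{-e_0}\lambda_0^{e_0}$-spread random member of $\mathcal U$ contained in $\mathcal C$.*

*Proof.* Retain each present inner element independently with probability $\lambda_0/\lambda$. The retained elements have density $q_0=\lambda_0n^{-1/d}$. Call a map on a piece retained if all its elements are retained.

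Apply Lemma 4 to each piece that has an edge. Here $\Phi\ge\lambda_0n$. For large $\lambda_0$, a union bound shows that whp every set of at least $\eta n$ vertices contains the image of a retained injection of each piece. By (2), a retained supply can then be chosen greedily.

Choose $\mathcal L$ uniformly among the retained supplies, if there are any. The group $\prod_j\operatorname{Sym}(W_j)$ preserves the law of the retained elements and acts transitively on supplies. So, conditional on its existence, $\mathcal L$ is a uniformly random supply. It is therefore whp good.

By Lemma 7, the expected number of retained maps on a piece $P$ that are not typical is
$$o\big(n^{|P|}q_0^{e(P)}\big)=o(n).$$
Let $\mathcal E$ be the event that $\mathcal L$ exists, is good, and has at most $\eta n$ members that are not typical. We have shown that $\mathbb P(\mathcal E)\to1$. Hence whp the present inner elements are such that $\mathcal E$ has conditional probability at least $1/2$. Fix such an outcome.

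Sample the retained elements and $\mathcal L$ conditional on $\mathcal E$. Delete the members of $\mathcal L$ that are not typical, and sample a tiling $M\in\mathcal U$ as in the definition of a good supply. Then $M\subseteq\mathcal C$.

Any $t\ge1$ candidates that can occur together in $M$ have disjoint images. They therefore use $e_0t$ distinct inner elements, all of which must be retained. The probability that these candidates all belong to $M$ is at most
$$2(\lambda_0/\lambda)^{e_0t}(Kn^{-m})^t.$$
This proves the lemma. ∎

Fix inner elements as in Lemma 8, and let $\mathcal R=\mathcal C_\pi$. Apply Theorem 3 on the ground set of all $n^h$ maps $V(F)\to[n]$. If $K_1\ge2C_0hK\lambda_0^{e_0}$, then
$$\text{whp }\mathcal R\text{ contains a member of }\mathcal U.\tag{3}$$

Let $A_\phi=\{\phi|_e:e\text{ a link}\}$. By (3) and Lemma 5, it remains to verify that $2\pi\le q^\ell$, where $\ell$ is the number of links, and that $\mathcal R$ is whp tame.

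### 3.2 The structure of the links

A set $J$ of links defines a graph on $\{0,\dots,m\}$: join two indices if some link of $J$ meets both corresponding pieces. Let $\operatorname{rk}J$ be $m+1$ minus the number of components of this graph. Rank is subadditive, and a nonempty $J$ meets at least $\operatorname{rk}J+1$ pieces.

Since pieces are tight, a union of $t$ pieces contains at most $d(t-1)$ links, with equality exactly when the union is tight. Summing over components gives
$$|J|\le d\operatorname{rk}J.\tag{4}$$
Call a nonempty $J$ *critical* if equality holds. In that case the union of the pieces in each component is tight. By maximality of the pieces, exactly one component has more than one index, and this component contains 0. Denote it by $I(J)$, so that $\operatorname{rk}J=|I(J)|-1$. In particular, critical sets exist only if $s<\infty$.

We can now check that $2\pi\le q^\ell$. We have
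$$\pi q^{-\ell}=\Delta\lambda^{-e(F)}n^{\ell/d-m}.$$
This is $o(1)$ if $\ell<dm$. Otherwise $V(F)$ is tight, so $e(F)\ge s$, and the expression is at most $\Delta/\lambda^s=K_1/C_1^s\le1/2$.

A *branch* is a critical set $B$ such that, in every partition of $B$ into at least two nonempty sets, the ranks of the parts sum to at least $\operatorname{rk}B+1$. Let $Z(B)$ be the set of vertices of $F$ in links of $B$. Note that $u\in Z(B)$. Define
$$w(B)=|B|+\sum_{i\in I(B)}e\big(\overline{Z(B)\cap P_i}\big).$$

**Lemma 9.** *Every branch has $w(B)\ge s$. Every critical set $J$ can be partitioned into branches $B_1,\dots,B_b$ such that the sets $I(B_j)\setminus\{0\}$ partition $I(J)\setminus\{0\}$.*

*Proof.* Put $T_i=\overline{Z(B)\cap P_i}$ and $T=\bigcup_{i\in I(B)}T_i$. Then
$$e(T)\ge w(B)=d(|I(B)|-1)+d\sum_{i\in I(B)}(|T_i|-1)=d(|T|-1).$$
So $T$ is tight and $e(T)=w(B)$. Since $u\in T$ and $|T|\ge2$, we get $w(B)\ge s$.

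Partition $J$ into as many nonempty sets $B_j$ as possible subject to $\sum_j\operatorname{rk}B_j=\operatorname{rk}J$. By (4), each $B_j$ is critical. By maximality, each is a branch. The sets $I(B_j)\setminus\{0\}$ cover $I(J)\setminus\{0\}$, and their sizes sum to its size. Hence they are disjoint. ∎

### 3.3 Counting overlaps

By (C1), the expected number of members of $\mathcal R$ sending a given $x\in V(F)$ to a given $v\in[n]$ is at most $K_0^m\Delta$. For $K_1\ge6$, Chernoff's inequality shows that whp
$$|\{\phi\in\mathcal R:\phi(x)=v\}|\le2K_0^m\Delta\quad\text{for all }x,v.\tag{5}$$

A *trace* of a branch $B$ is a map $\chi:Z(B)\to[n]$ that is the restriction of a candidate and satisfies $\chi|_e\in A(\mathcal R)$ for every $e\in B$.

**Lemma 10.** *Whp the following hold for every branch $B$, with implied constants depending only on $F$.*

*(i) There are $O(\Delta)$ traces with any prescribed value at $u$.*

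*(ii) There are $O(1)$ traces with any prescribed restriction to a link $e\in B$.*

*Proof.* If there is a branch, then $s<\infty$ and $K_0=2$. Call a trace *pure* if it is the restriction of a member of $\mathcal R$, and *mixed* otherwise.

For pure traces, (i) follows from (5). A link meets at least two pieces. So, by (C2), the expected number of members of $\mathcal R$ extending a given link element is $\tilde O(1/n)$. The probability that there are more than $k$ is $\tilde O(n^{-k-1})$. A union bound over the $O(n^k)$ elements proves (ii) for pure traces.

It now suffices to show that whp, for every $x\in Z(B)$ and $v\in[n]$, there are $O(1)$ mixed traces with $\chi(x)=v$.

Fix $x$ and $v$. A *witness* is a family $\mathbf w=(\phi_e)_{e\in B}$ of candidates, not all equal, with the following property: some restriction $\chi$ of a candidate to $Z(B)$ satisfies $\chi(x)=v$ and $\chi|_e=\phi_e|_e$ for all $e\in B$. The witness determines $\chi$. Write $[\mathbf w]$ for its set of entries. Every mixed trace with $\chi(x)=v$ has a witness with $[\mathbf w]\subseteq\mathcal R$.

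We claim that, uniformly over $\mathcal A\subseteq\mathcal C$ with $|\mathcal A|\le|B|$,
$$\sum_{\mathbf w:\ [\mathbf w]\not\subseteq\mathcal A}\pi^{|[\mathbf w]\setminus\mathcal A|}=\tilde O(1/n).\tag{6}$$

A witness in this sum defines a partition $B=J_0\cup J_1\cup\dots\cup J_t$. Here $J_0=\{e:\phi_e\in\mathcal A\}$, and the other parts correspond to the $t\ge1$ distinct entries outside $\mathcal A$. The set $J_0$ may be empty, but at least two parts are nonempty. Fix the partition and the entries on $J_0$, in $O(1)$ ways.

The map $\chi$ is now prescribed at some vertex in each of at least $\operatorname{rk}J_0+1$ pieces. If $J_0$ is empty, this follows from $\chi(x)=v$. By (C1), there are $\tilde O(n^{\operatorname{rk}B-\operatorname{rk}J_0})$ choices for $\chi$.

Given $\chi$, (C2) leaves $\tilde O(n^{m-\operatorname{rk}J_j})$ choices for the entry belonging to $J_j$, for each $j\ge1$. Each such entry has weight $\pi=\tilde O(n^{-m})$. The total contribution is therefore
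$$\tilde O\big(n^{\operatorname{rk}B-\sum_{j=0}^t\operatorname{rk}J_j}\big)=\tilde O(1/n),$$
because $B$ is a branch. This proves (6).

Apply (6) first with $\mathcal A=\emptyset$ and then with $\mathcal A=[\mathbf w]$. The expected number of pairs of witnesses $\mathbf w,\mathbf w'$ with all entries in $\mathcal R$ and $[\mathbf w']\not\subseteq[\mathbf w]$ is $\tilde O(n^{-2})$. Whp there is no such pair for any $x,v$. Then, for each $x,v$, all witnesses with entries in $\mathcal R$ have the same set of entries, so there are at most $|B|^{|B|}$ of them. ∎

### 3.4 Completion of the proof of Theorem 6

Assume (5) and the conclusions of Lemma 10. We show that $\mathcal R$ is tame.

Fix $\phi\in\mathcal R$. For a set $J$ of links and $e\in J$, let $X_{J,e}$ count the candidates $\phi'$ such that $\phi'|_e=\phi|_e$ and $\phi'|_{e'}\in A(\mathcal R)$ for every $e'\in J$. The left side of (1) is at most
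$$\sum_J\sum_{e\in J}\pi q^{-|J|}X_{J,e}.\tag{7}$$

**Suppose $J$ is not critical.** Choose $\phi'$ by exploring the components defined by $J$. Once its value at one vertex of a piece is known, (C1) leaves $\tilde O(1)$ choices on that piece. Once its value at one vertex of a link in $J$ is known, (5) leaves $\tilde O(1)$ choices on that link.

Thus the component containing $e$ contributes a factor $\tilde O(1)$, and each of the other $m-\operatorname{rk}J$ components contributes $\tilde O(n)$. Since (4) is strict,
$$\pi q^{-|J|}X_{J,e}=\tilde O\big(n^{|J|/d-\operatorname{rk}J}\big)=o(1).$$

**Suppose $J$ is critical.** Take branches $B_1,\dots,B_b$ as in Lemma 9, with $e\in B_1$. The restriction of $\phi'$ to each $Z(B_j)$ is a trace. There are $O(1)$ choices for the first trace, and it determines $\phi'(u)$. There are then $O(\Delta)$ choices for each further trace. Completing the pieces using (C1) gives
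$$X_{J,e}=O\Big(\Delta^{b-1}\,n^{m-\operatorname{rk}J}\,\lambda^{e_0-\sum_j(w(B_j)-|B_j|)}\Big).$$
Since $q^{-|J|}=\lambda^{-|J|}n^{\operatorname{rk}J}$ and $w(B_j)\ge s$, we obtain
$$\pi q^{-|J|}X_{J,e}=O\Big(\prod_{j=1}^b\Delta\lambda^{-w(B_j)}\Big)=O\big((K_1/C_1^s)^b\big).$$
The implied constant depends only on $F$.

For large $C_1$, the sum (7) is therefore at most $1/4$. So $\mathcal R$ is whp tame. Under the coupling of Lemma 5, whp every member of $\mathcal R$ is present. Together with (3), this proves Theorem 6. ∎

## 4. Proof of Theorem 1

**Upper bound.** Take $F=H$ and a root $u$ with $s_d(H,u)=s$. Apply Theorem 6 with
$$r=1,\qquad W_1=[n],\qquad \eta=h^{-2},\qquad N=n/h+\lfloor\eta n\rfloor,$$
and with $\mathcal U$ the family of tilings that cover $[n]$. Condition (2) holds.

Every supply is good. Indeed, after the deletions, keep exactly $n/h$ maps on each of $P_1,\dots,P_m$. These leave $n/h$ vertices uncovered, which will be the images of $u$. Independently for each $i\in[m]$, match these vertices to the kept maps on $P_i$ by a uniformly random bijection. This gives a random member of $\mathcal U$. Since $a(a-1)\cdots(a-t+1)\ge(a/3)^t$ for $t\le a$, it is $(3h/n)^m$-spread. Theorem 6 gives the upper bound.

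**Lower bound.** The following two lemmas describe the standard obstructions, in a form that also applies to perturbed graphs.

**Lemma 11.** *For all $k,h$ and $d,\xi>0$ there is $c>0$ such that, if $p\le cn^{-1/d}$, then whp $G^k(n,p)$ does not contain $\xi n$ disjoint $h$-vertex subgraphs $F$ with $m_1(F)\ge d$.*

*Proof.* Each such subgraph contains a set $S$ with $2\le|S|\le h$ spanning at least $d(|S|-1)$ edges. The expected number of such sets is $O(cn)$, and the events for disjoint sets are independent. The probability of having $t=\lceil\xi n\rceil$ disjoint ones is at most $(O(cn))^t/t!$. This is $o(1)$ for small $c$. ∎

**Lemma 12.** *For all $k,h$, $d>0$ and finite $s\ge1$ there is $c>0$ such that, if $p\le cn^{-1/d}(\log n)^{1/s}$, then whp the following holds. Whenever the vertices of $G^k(n,p)$ are covered by disjoint $h$-vertex subgraphs, one of these subgraphs $F$ satisfies $m_1(F)\le d$ and $s_d(F)>s$.*

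*Proof.* By monotonicity, assume $p=cn^{-1/d}(\log n)^{1/s}$. Call a set $S$ with $2\le|S|\le h$ *overfull* if it spans more than $d(|S|-1)$ edges. For some $\theta=\theta(d,h)\in(0,1/2)$, the expected number of overfull sets is $O(n^{1-2\theta})$.

Let $X_v$ count the subgraphs $T$ of $G^k(n,p)$ that contain $v$ and satisfy
$$2\le v(T)\le h,\qquad m_1(T)\le d,\qquad e(T)=d(v(T)-1)\le s.$$
Then $\mathbb EX_v=O(c^s\log n)$. For small $c$, Harris's inequality gives
$$\mathbb P(X_v=0)\ge\exp(-2\mathbb EX_v)\ge n^{-\theta}.$$

Put $X=\sum_vX_v$ and $Y=|\{v:X_v>0\}|$. Both $X-Y$ and $X+Y$ are increasing. Their covariance is nonnegative by Harris's inequality, so $\operatorname{Var}Y\le\operatorname{Var}X$.

If two possible subgraphs $T,T'$ share an edge, then
$$v(T\cup T')-e(T\cup T')/d=2-\big(v(T\cap T')-e(T\cap T')/d\big)\le1.$$
Hence $\operatorname{Var}X=\tilde O(n)$. By Chebyshev's inequality, whp at least $n^{1-\theta}/2$ vertices have $X_v=0$.

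Whp there are only $o(n^{1-\theta})$ overfull sets. In any cover as in the statement, some $F$ therefore contains a vertex $v$ with $X_v=0$ and contains no overfull set. It has $m_1(F)\le d$ and $s_d(F,v)>s$. ∎

The lower bound in Theorem 1 follows from Lemma 11 when $s=\infty$, and from Lemma 12 otherwise. ∎

## 5. Proof of Theorem 2(b)

If $G$ is a blow-up of a pattern $Q$, each copy of $H$ in $G\cup G(n,p)$ defines a map $f:V(H)\to V(Q)$. The corresponding copy of $H_f$ lies in $G(n,p)$. In a blow-up, a vertex with a loop becomes a clique.

**Space and covering.** Suppose $d>0$. Let $G$ be complete $r$-partite, with parts $2,\dots,r$ of size $\lfloor(1-\alpha)n\rfloor$. Its first part has size $\tau n+O(1)$. Since $\alpha\notin E_h$, we have $\tau<1-\alpha$, and so $\delta(G)\ge\alpha n$.

In any $H$-factor, at most $(\tau n+O(1))/(\lfloor\tau h\rfloor+1)$ copies have more than $\tau h$ vertices in the first part. The remaining $\Omega(n)$ copies have $m_1(H_f)\ge d$. By Lemma 11, whp there is no factor when $p\le cn^{-1/d}$.

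If $s<\infty$, no $r$-colouring has both $m_1(H_f)\le d$ and $s_d(H_f)>s$. By Lemma 12, whp there is no factor when $p\le cp_1$.

**Divisibility.** Suppose $\mu>0$ and $p=o(n^{-1/\mu})$. Choose $Q\in\mathcal D$ with $\mu(Q)=\mu$. Let $\Lambda$ be the group generated by the size vectors of the maps with $m_0(H_f)<\mu$. By Markov's inequality, whp every $h$-vertex subgraph of $G(n,p)$ has $m_0<\mu$. In that case a perturbed blow-up of $Q$ can have an $H$-factor only if its vector of part sizes lies in $\Lambda$.

If $Q=K_r$, take parts as equal as possible. If $Q=K_a\sqcup K_b$, divide the vertices between the components in the ratio $\kappa(a):\kappa(b)$, and equally within each component. The minimum degrees are
$$(1-1/r)n-O(1)\qquad\text{and}\qquad\frac{n}{\kappa(a)+\kappa(b)}-O(1),$$
respectively. Both exceed $\alpha n$ by $\Omega(n)$.

If $\Lambda=\{0\}$, we are done. Otherwise $\Lambda$ contains a vector with coordinate sum $h$. By the definition of $\mu(Q)$, it must then omit some difference $\mathbf e_x-\mathbf e_y$ of unit vectors. By moving at most one vertex, we can therefore make the vector of part sizes lie outside $\Lambda$. ∎

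## 6. Proof of Theorem 2(a)

### 6.1 Standard results

A pair of vertex sets is *$(\varepsilon,\delta)$-super-regular* if it is $\varepsilon$-regular and each vertex is adjacent to at least a $\delta$-fraction of the opposite set. We use the degree form of the regularity lemma and the slicing and counting lemmas [19]. We also use the four-cycle criterion: a bipartite graph of density $\theta$, bounded away from zero, is $\varepsilon$-regular if its four-cycle homomorphism density is sufficiently close to $\theta^4$ (see, for example, [21, Section 2.1]).

We need the following special cases of two further results.

**Komlós's theorem** [18]. *Let $0<b_1<b_2$ be integers, $r\ge2$ and $\varepsilon>0$. Put $\beta'=b_2/(b_1+(r-1)b_2)$. Every sufficiently large graph $R$ with $\delta(R)\ge(1-\beta')|R|$ has disjoint copies of the complete $r$-partite graph $K_{b_1,b_2,\dots,b_2}$ covering all but $\varepsilon|R|$ vertices.*

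**Spread clique factors** (Nenadov and Pham [21]; see also [22]). *For $m\ge1$ and $\delta>0$ there are $\varepsilon,K>0$ such that the following holds for large $L$. If $m+1$ sets of size $L$ are pairwise $(\varepsilon,\delta)$-super-regular, then there is a $KL^{-m}$-spread random partition of their union into transversal cliques.*

The spread blow-up lemma in [21] gives a random embedding of $L$ disjoint cliques in which any $t$ prescribed vertex images occur with probability $(O(1/L))^t$. The form above follows by summing over the at most $L$ preimages of each prescribed clique.

Finally, a uniformly random supply is obtained from a fixed one by permuting each $W_j$ uniformly at random. By Azuma's inequality, a statistic that changes by $O(1/n)$ under a transposition is within $n^{-1/4}$ of its mean with probability $1-e^{-\Omega(\sqrt n)}$. We call this *permutation concentration*.

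### 6.2 Setup

Let $f_0$ be a colouring attaining $d$, and put
$$\sigma=|f_0^{-1}(1)|,\qquad \beta^*=\frac{h-\sigma}{(r-1)h}.$$
Since $\alpha\notin E_h$, we have $\sigma<\tau h<h/r$, and hence
$$\frac1r<1-\alpha<\beta^*\le\frac1{r-1}.$$
Choose integers $0<b_1<b_2$ with $\beta'=b_2/(b_1+(r-1)b_2)\in(1-\alpha,\beta^*)$. Choose $\gamma>0$ so that
$$\alpha-\gamma>1-\beta',\qquad \beta'+2\gamma<\beta^*,\qquad [\alpha-\gamma,\alpha]\cap E_h=\emptyset.$$
Then choose $\varepsilon\ll\nu\ll\delta\ll\gamma$, all small also in terms of $H$ and $\alpha$. The constant $C$ is chosen last.

If $d>0$, choose an $r$-colouring $g$ and a vertex $u$ such that $F=H_g$ has $m_1(F)\le d$ and $s_d(F,u)=s$. We may assume $g(u)=1$. Let $P_0,\dots,P_m$ be the pieces of $F$. Each is connected in $F$, so $g$ is constant on it.

If $d=0$, take a proper $r$-colouring $g$, any $u$, and singleton pieces, again with $g(u)=1$. Then $F=H_g$ has no edges. In this case each use of Theorem 6 below is replaced by the observation that the existence of a good supply implies $\mathcal U\ne\emptyset$.

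Call an injection $V(H)\to V(G)$ *admissible* if it maps all edges of $E(H)\setminus E(F)$ into $G$.

**Lemma 13.** *There is a constant $\rho>0$ such that, for large $n$, the set $V(G)$ can be partitioned into a set $V_0$ of size at most $\varepsilon n$ and **cells** of size at least $\rho n$, with a graph $R$ on the cells satisfying the following.*

*(i) Edges of $R$ are $\varepsilon$-regular pairs of density at least $\delta$. Every edge of $R$ lies in a $K_r$.*

*(ii) The cells are partitioned into $r$-cliques of $R$, called **groups**. Within a group all pairs are $(\varepsilon,\delta)$-super-regular, and each cell contains at most a $(\beta'+\varepsilon)$-fraction of the group's vertices.*

*(iii) If two components of $R$ have clique numbers $\omega,\omega'$, then $\kappa(\omega)+\kappa(\omega')\le1/(\alpha-\gamma)$.*

*Proof.* Apply the regularity lemma with parameter $\varepsilon_0\ll\varepsilon$, density cutoff $3\delta$, and sufficiently many clusters. The reduced graph has relative minimum degree at least $\alpha-\gamma/2$. Apply Komlós's theorem with error $\varepsilon_0$, and put the uncovered clusters in the exceptional set. The remaining reduced graph $R_0$ has $\delta(R_0)\ge(\alpha-\gamma)|R_0|$.

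Any $r-1$ vertices of $R_0$ have a common neighbour, so every edge lies in a $K_r$. By Turán's theorem, a component with clique number $\omega$ has at least $\kappa(\omega)(\alpha-\gamma)|R_0|$ vertices. This gives (iii) for $R_0$.

In each copy of $K_{b_1,b_2,\dots,b_2}$, split every cluster of the small class into $b_2$ equal cells, and every other cluster into $b_1$ equal cells. Discard $O(1)$ vertices for rounding. Each class gives $b_1b_2$ cells, so we can form $b_1b_2$ groups with sizes in the ratio $b_1:b_2:\dots:b_2$.

Join two cells in $R$ when their clusters are adjacent in $R_0$. This preserves the assertions about cliques and components. Finally, move to $V_0$ every vertex adjacent to less than a $2\delta$-fraction of some other cell in its group. Each cell loses an $O(\varepsilon_0)$-fraction of its vertices. The slicing lemma gives the remaining assertions. ∎

For $f:V(H)\to V(R)$, a copy of $H$ has *type $f$* if each $x$ is placed in the cell $f(x)$. Suppose at least a $\delta$-fraction of each cell used by $f$ is available. The counting lemma gives $\Omega(n^h)$ injections of type $f$ into the available vertices that map $E(H)\setminus E(H_f)$ into $G$. By Lemma 4,
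$$\mathbb P\big(G\cup G(n,q)\text{ has no available copy of type }f\big)\le e^{-c'\Phi}.\tag{8}$$
Here $\Phi$ is computed for $H_f$ at density $q$, and $c'>0$ does not depend on $C$. If $H_f$ has no edges, the probability is zero.

The graph $G(n,p)$ contains the union of four independent copies of $G(n,p/4)$. We use one in each of the following steps.

### Step 1: covering the exceptional vertices

Any $r-1$ vertices of $G$ have at least $\tau n$ common neighbours. So each vertex $v$ has at least $(\tau n)^r$ ordered cliques $(x_1,\dots,x_r)$ with $x_2,\dots,x_r\in N_G(v)$: choose $x_2,\dots,x_r$ first and $x_1$ last. By supersaturation [8], there are at least $\xi n^{h-1}$ admissible injections sending $u$ to $v$, where $\xi=\xi(H,\alpha)>0$.

Let $\mathcal U$ consist of the tilings $\{\phi_v:v\in V_0\}$ by admissible injections with $\phi_v(u)=v$ that use at most a $2\sqrt\varepsilon$-fraction of each cell. We apply Theorem 6 with the single set $W_1=[n]$, with $N=n/h$, and with $\eta=\varepsilon$.

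In a random supply there are $N^m$ ways to select one map on each of $P_1,\dots,P_m$. Each selection is a uniformly random injection on $V(H)\setminus\{u\}$. By permutation concentration, whp, for every $v$, at least $\xi N^m/2$ selections become admissible injections on adding $u\mapsto v$. We show that such a supply is good.

After the deletions, process the vertices of $V_0$ in order. At each step, forbid the selection from using $V_0$, any previously used vertex, or any cell of which at least a $\sqrt\varepsilon$-fraction has been used. At most $2h\sqrt\varepsilon n$ vertices are forbidden.

Each forbidden vertex and each deleted map excludes at most $N^{m-1}$ selections. So at least $\xi N^m/4$ choices remain. Choose one uniformly. The resulting tiling belongs to $\mathcal U$ and is $4/(\xi N^m)$-spread.

By Theorem 6, whp we can cover $V_0$ by disjoint copies of $H$ using at most a $2\sqrt\varepsilon$-fraction of each cell. Remove these copies.

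### Step 2: correcting divisibility

Let $\Lambda\subseteq\mathbb Z^{V(R)}$ be generated by the size vectors of the types $f$ with $m_0(H_f)\le\mu$. Since $\mu(K_r)\le\mu$ and every edge of $R$ lies in a $K_r$, we have $\mathbf e_X-\mathbf e_{X'}\in\Lambda$ for adjacent cells $X,X'$. The same follows for any two cells in one component.

Consider two different components. Let $a,b$ be their clique numbers, with any value at least $h$ replaced by $\infty$. Lemma 13(iii) and the choice of $\gamma$ give $K_a\sqcup K_b\in\mathcal D$.

Every map into this pattern lifts to a type supported on the two components, without enlarging $H_f$. To do this, identify a finite clique of the pattern with a clique of $R$, and send the vertices assigned to $K_\infty$ injectively into a $K_h$. Since $\mu(K_a\sqcup K_b)\le\mu$, the group $\Lambda$ contains a vector supported on the two components whose coordinate sums on them are $1$ and $-1$.

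Thus $\Lambda$ contains all differences of unit vectors. It also contains a vector with sum $h$. So it contains every vector whose sum is divisible by $h$, including the vector of current cell sizes.

Put $D=h-r\sigma>0$ and $M=(r-1)hD$. Write the vector of cell sizes as an integer combination of the generators, and reduce each coefficient modulo $M$. We obtain a list of $O(1)$ types such that removing disjoint copies of these types makes every cell size divisible by $M$.

Split this step's random graph into $O(1)$ independent graphs of density $\Omega(p)$, one for each required copy. For each required type, either $H_f$ has no edges, or $\Phi\to\infty$ because $p/p_2\to\infty$. By (8), whp we can remove the copies one after another. Each cell has now lost at most a $3\sqrt\varepsilon$-fraction of its vertices.

### Step 3: balancing each group

Consider a group with current cell sizes $z_1,\dots,z_r$ and total size $z$. Each $z_j$ is divisible by $M$ and is at most $(\beta^*-\gamma)z$. Since $(r-1)\beta^*\le1$, each is also at least $\gamma z$.

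Let $L$ be the largest multiple of $M$ with $rhL\le\gamma z$. Since $\delta\ll\gamma$, the number $L$ is at least $\delta$ times the original size of every cell in the group.

Reserve $L$ vertices in each cell so that every remaining vertex of the group has at least $\delta L/3$ reserved neighbours in every other cell of the group. A random choice has this property whp.

A *$j$-bundle* consists of $r-1$ disjoint copies of $H$, coloured by $f_0$. In each copy, colour 1 is placed in cell $j$. The other colours are rotated cyclically through the other cells. A $j$-bundle uses $h-\sigma$ vertices from each other cell, and $(r-1)\sigma=h-\sigma-D$ vertices from cell $j$.

Set
$$A=\frac{z-rhL}{(r-1)h},\qquad a_j=\frac{A(h-\sigma)+hL-z_j}{D}.$$
These are integers by the choice of $M$, and direct summation gives $\sum_ja_j=A$. They are nonnegative because
$$A(h-\sigma)=\beta^*(z-rhL)\ge(\beta^*-\gamma)z\ge z_j.$$
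Removing $a_j$ $j$-bundles for every $j$ leaves exactly $hL$ vertices in each cell.

All the types involved have $m_1(H_f)\le d$. So either $H_f$ has no edges, or $\Phi\ge Cn/4$. For large $C$, (8) permits a union bound over all $2^n$ sets of available vertices. At least $L$ unreserved vertices remain in each cell throughout the removal. Hence whp all the bundles can be removed greedily, avoiding the reserved vertices.

Each group is now reduced to sets $W_1,\dots,W_r$ of size $hL$, where $L\ge\delta\rho n$. These sets are pairwise $(\sqrt\varepsilon,\delta_1)$-super-regular, with $\delta_1=\delta/(3h)$.

### Step 4: completing each group

Fix a group. Let $\mathcal U$ be the family of tilings by admissible injections that cover exactly $W_1\cup\dots\cup W_r$. We apply Theorem 6 with
$$N=L+\lfloor\nu L\rfloor,\qquad \eta=\nu^2\delta\rho.$$
Condition (2) holds. We must show that a random supply is whp good.

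For $i\in[m]$, let $\mathcal L_{j,i}$ be its list of maps $P_i\to W_j$. Let $\mathcal L_{j,0}$ be the set of vertices of $W_j$ that it leaves uncovered, viewed as maps on $P_0$. Two maps into different sets $W_j$ are *compatible* if their images are completely joined in $G$. Maps into the same $W_j$ are always compatible.

Put $\delta_2=\delta_1^{h^2}/2$. Whp, for all $j\ne j'$ and all $i,i'\in\{0,\dots,m\}$:

1. The compatibility graph between $\mathcal L_{j,i}$ and $\mathcal L_{j',i'}$ is $\nu^2$-regular, with density at least $\delta_2$.
2. Every vertex of $W_j$ is compatible with at least a $\delta_2$-fraction of $\mathcal L_{j',i'}$.

To see the first assertion, let $\theta\ge\delta_1$ be the density of $(W_j,W_{j'})$, and put $x=|P_i|$ and $y=|P_{i'}|$. Apply the counting lemma to $K_{x,y}$ and $K_{2x,2y}$. The expected edge and four-cycle densities of the compatibility graph are $\theta^{xy}$ and $\theta^{4xy}$, up to errors that tend to zero with $\varepsilon$ and $1/n$. Permutation concentration and the four-cycle criterion give the assertion. For the second, the expected fraction is at least $\delta_1^h-o(1)$, and permutation concentration applies again.

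Fix a supply with these properties, and delete any set of at most $\eta n\le\nu^2L$ members. Also delete each member of the supply that is compatible with less than a $\delta_2/2$-fraction of some $\mathcal L_{j',i'}$. By regularity, this removes at most $rh\nu^2N$ further members from each list. At least $L$ members remain in each list. Keep exactly $L$, and call the resulting class $\mathcal L^*_{j,i}$.

Let $\mathcal L^*_{j,0}$ be the set of $L$ vertices of $W_j$ not covered by the kept maps. Each starred class differs from the original class in at most $h\nu L$ members. The two properties above and the second deletion therefore show that all pairs of starred classes are $(\nu^{1/3},\delta_2/4)$-super-regular in the compatibility graph.

For each $t\in\mathbb Z/r\mathbb Z$, consider the $m+1$ classes
$$\mathcal L^*_{g(P_i)+t,\ i},\qquad i=0,\dots,m,$$
where the first index is taken modulo $r$. As $t$ varies, each starred class occurs exactly once. Independently for each $t$, take an $O(L^{-m})$-spread partition of these classes into transversal cliques.

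Each clique defines an injection on $V(H)$. It is admissible, because pieces of different colours lie in different sets $W_j$ and are compatible. Together the cliques form an $O(n^{-m})$-spread random member of $\mathcal U$, built from the kept maps. Thus the supply is good.

By Theorem 6, whp the remaining vertices of the group have an $H$-factor. There are $O(1)$ groups, so whp this holds for all of them. Together with the copies removed in Steps 1–3, this gives an $H$-factor of $G\cup G(n,p)$. ∎

## 7. Examples

In these examples, points of $E_h$ inside the stated intervals are covered by monotonicity.

**Cliques.** Let $H=K_h$ and $1-j/h<\alpha<1-(j-1)/h$. Subject to $|f^{-1}(1)|\le\tau h$, the least possible size of the largest colour class is $j$. So $d=j/2$. The first class has fewer than $j$ vertices, and we may make it nonempty, so $s=\infty$.

Moving one vertex into the first class keeps $m_1(H_f)\le j/2$. When $r=2$, so does moving one vertex from the second class to another component of a pattern. These moves and their symmetric versions generate the required groups, so $\mu<d$. We recover the threshold $n^{-2/j}$ of [12].

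**A logarithm on an interval.** Let $H$ be $K_5$ minus an edge, and let $2/5<\alpha<1/2$. Every partition of $H$ into two induced forests consists of an edge and a three-vertex path. Thus $d=s=1$, and the size vectors $(2,3)$ and $(3,2)$ show that $\mu(K_2)<1$.

Every other pattern in $\mathcal D$ has a loop. Placing all but at most one vertex of $H$ on that loop generates the required group, and the edges of $H_f$ then form at most a star. Hence $\mu<1$ and
$$p(H,\alpha)=\frac{\log n}{n}\qquad(2/5<\alpha<1/2).$$

**A threshold set by divisibility.** Let $H=K_{2,3}$ and $2/5<\alpha<1/2$. Then $d=0$ and $\mu(K_2)=0$. Every nontrivial cut of $H$ contains two adjacent edges, so $\mu(K_\infty\sqcup K_\infty)\ge2/3$. Separating a vertex of degree two shows that $\mu(Q)\le2/3$ for every disconnected $Q\in\mathcal D$. Hence
$$p(K_{2,3},\alpha)=n^{-3/2}\qquad(2/5<\alpha<1/2).$$
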